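\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tg}{\tilde g}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sec}{\operatorname{Sec}}

\begin{document}
\title[Negatively curved K\"ahler metrics]{Negatively curved K\"ahler metrics
on Stein manifolds and the Heisenberg solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Stein manifold $M$ is homotopy equivalent to a complete
Riemannian manifold of nonpositive curvature if and only if, for large $k$, the
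product $M\times\C^k$ admits a complete K\"ahler metric of negative sectional
curvature. A main step is that every complete negatively curved Riemannian
manifold is a totally geodesic deformation retract of a complete negatively
curved K\"ahler manifold. No finiteness or pinching is assumed. The metrics come
from an ansatz extending that of the Heisenberg-invariant expanding
K\"ahler-Ricci solitons of Maschler and Ream. The same curvature formula proves,
in every dimension, their conjecture on the sectional curvature of these
solitons.
\end{abstract}

\section{Introduction}

Complete K\"ahler manifolds of negative sectional curvature have been studied
for a long time, mostly through the restrictions they obey. A simply connected
one is Stein \cite{wu,gw} and symplectomorphic to $\R^{2m}$ \cite{mc}. Compact
ones are subject to the rigidity theory of harmonic maps \cite{siu,ct}. Much
less is known about which complex manifolds carry such metrics.

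Examples beyond the ball quotients include branched covers \cite{ms,gh},
rotationally symmetric metrics on $\C^m$ \cite{se}, and the domains of
\cite{o1,o2}. Negative \emph{bisectional} curvature is known in greater
generality \cite{ba,bg,wy}. It passes to complex submanifolds and to sums of
metrics, whereas negative sectional curvature does not. Maschler and Ream
\cite{mr} found complete expanding K\"ahler-Ricci solitons invariant under the
Heisenberg group. They proved that these are negatively curved in complex
dimension two, and conjectured the same in all dimensions.

Our main result answers the existence question for all Stein manifolds, up to
multiplication by $\C^k$. It is an Oka principle, in that the only obstruction
comes from the homotopy type.

\begin{theorem}\label{oka}
For a Stein manifold $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ is homotopy equivalent to a complete Riemannian manifold of
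nonpositive sectional curvature.
\item[(ii)] For all sufficiently large $k$, the complex manifold
$M\times\C^k$ admits a complete K\"ahler metric of negative sectional curvature.
\end{enumerate}
\end{theorem}

See Proposition~\ref{stein} and subsection~\ref{final} for the proof. The
manifold $M$ may have infinite topological type. Together with Wu's theorem,
Theorem~\ref{oka} shows that a simply connected complex manifold satisfies (ii)
exactly when it is Stein and contractible.

The factor $\C^k$ cannot be dropped, as Ramanujam's contractible affine surface
\cite{ra} is not homeomorphic to $\R^4$. Nor can one ask in (ii) for a negative
upper bound on the curvature, by the Schwarz lemma. We do not determine the
least $k$, and we claim no lower curvature bound.

The proof passes through a statement on totally real submanifolds.

\begin{theorem}\label{tube}
Let $N$ be a properly embedded totally real submanifold of a complex manifold
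$X$, with $\dim N\ge2$, and let $g_N$ be a complete Riemannian metric on $N$ of
negative sectional curvature. Every neighborhood of $N$ contains a Stein tubular
neighborhood with a complete K\"ahler metric of negative sectional curvature,
for which $N$ is totally geodesic with induced metric $g_N$. This metric has a
global potential.
\end{theorem}

Taking for $X$ a complexification of $N$ gives such a K\"ahler structure on
$TN$. Another consequence is the following.

\begin{cor}\label{types}
Every complete Riemannian manifold of nonpositive sectional curvature is
homotopy equivalent to a pseudoconvex domain in some $\C^m$ having a complete
K\"ahler metric with $\Sec\le-1$.
\end{cor}

Thus complete K\"ahler manifolds with $\Sec\le-1$ have the same fundamental
groups as complete Riemannian manifolds with $\Sec\le0$. For the latter groups
see the survey \cite{be}. By contrast, a closed real hyperbolic manifold of
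dimension at least three does not have the fundamental group of any compact
K\"ahler manifold \cite{ct}.

Finally, we prove the conjecture of \cite{mr}.

\begin{theorem}\label{conj}
In every complex dimension $m\ge2$, the Maschler--Ream soliton satisfies the
sharp bounds
\[
-\frac2{m+1}<\Sec<0.
\]
Its curvature operator is negative definite on $(1,1)$-forms.
\end{theorem}

See subsection~\ref{solitons}, where the curvature is written as a Laplace
transform.

We now describe the method and its relation to earlier work. The solitons of
\cite{mr} belong to Calabi's ansatz \cite{ca}. They have the form
$\ddb\chi(\psi)$, where the level sets of $\psi$ are copies of the Heisenberg
group. That group osculates any strictly pseudoconvex hypersurface, so we allow
$\psi$ to be an arbitrary strictly plurisubharmonic function. Klembeck \cite{kl}
studied the case $\chi=-\log(-\psi)$ near a boundary. We find that the curvature
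is negative wherever $d\psi\ne0$, once $\chi'''/\chi''-\chi''/\chi'$ is large and
$\chi$ satisfies some simple inequalities. We then arrange for all critical
points of $\psi$ to lie in a thin tube about a totally real manifold $N$, whose
own curvature makes up for the degeneracy there. Since $N$ is in general not
compact, the width of the tube has to vary.

The closest Riemannian result known to us is Anderson's construction of
negatively curved metrics on vector bundles over closed negatively curved
manifolds \cite{an}. We also use Grauert's tubes \cite{gr}, almost holomorphic
extensions \cite{hw}, the warped products of Bishop and O'Neill \cite{bo}, and
Mazur's stable diffeomorphism theorem \cite{ma,si}.

Section~\ref{general} gives the curvature formula and two criteria for
negativity. Section~\ref{heis} specializes the formula to the Heisenberg ansatz
and proves Theorem~\ref{conj}. Section~\ref{real} proves Theorem~\ref{tube}.
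In Section~\ref{global} we extend the potential from a tube to all of
$M\times\C^k$, and prove Theorem~\ref{oka} and Corollary~\ref{types}. The
appendix contains the form of Mazur's theorem that we need.

\section{The general framework}\label{general}

\subsection{Conventions}
Manifolds are connected. ``Negatively curved'' always refers to the Riemannian
sectional curvature. We identify the form $\omega=\ddb\Phi$ with the metric in
which $\xi+\bar\xi$ has squared length $2\Phi_{i\bar j}\xi^i\bar\xi^j$. Its
curvature tensor is
\[
R_{i\bar jk\bar l}=-\Phi_{i\bar jk\bar l}
+g^{a\bar b}\Phi_{ik\bar b}\Phi_{\bar j\bar la}.
\]
For a hermitian matrix $A$ put
$\RR(A)=R_{i\bar jk\bar l}A^{i\bar j}A^{k\bar l}$ and
$\|R\|=\sup|\RR(A)|/|A|^2$. If a real plane has the orthonormal basis
$e=\xi+\bar\xi$, $e'=\zeta+\bar\zeta$, we call
$A^{i\bar j}=i(\xi^i\bar\zeta^j-\zeta^i\bar\xi^j)$ its matrix. Then
\begin{equation}\label{plane}
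\Sec(e,e')=\RR(A),\qquad |A|^2+(\tr A)^2=\tfrac12\big(1+3\omega(e,e')^2\big).
\end{equation}

\subsection{The curvature of the ansatz}
Let $\psi$ be a smooth real function on a complex manifold, and $\chi$ a function
of one variable with $\chi',\chi''>0$. Put
\[
\phi=\chi',\qquad h=\chi''/\chi',\qquad \eta=h'/h,
\]
all evaluated at $\psi$. With $g_{i\bar j}=\psi_{i\bar j}$ and $p_i=\psi_i$, the
form $\ddb\chi(\psi)$ has components
\[
\tg_{i\bar j}=\phi\,(g_{i\bar j}+h\,p_i\bar p_j).
\]
Consider a point where $\tg>0$, and coordinates in which $\psi_{ik\bar j}=0$ at
that point. There we set
\[
R_{i\bar jk\bar l}=-\psi_{i\bar jk\bar l},\qquad S_{ik}=\psi_{ik},\qquad
t=S-(h-\eta)\,p\otimes p.
\]
For hermitian $A$, let $\tr A$ and $|A|$ be taken with respect to $g$, and put
\[
q=A^{i\bar j}p_i\bar p_j,\quad
W=q\tr A+g_{i\bar l}\,p_k\bar p_jA^{i\bar j}A^{k\bar l},\quad
\Sigma_t=t_{ik}\bar t_{jl}A^{i\bar j}A^{k\bar l}.
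\]

\begin{lemma}\label{formula}
The curvature of $\tg$ is given by
\begin{equation}\label{main}
\begin{split}
-\frac{\tilde\RR(A)}{\phi h}={}&-\frac{\RR(A)}h+|A|^2+(\tr A)^2+2\eta W\\
&+(\eta'+h\eta)q^2+\big(1-\phi h|p|^2_{\tg}\big)\Sigma_t.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\chi(\psi)$ and
$E=2\re(S_{ik}\bar p_j\bar p_lA^{i\bar j}A^{k\bar l})$. We have $\chi''=\phi h$,
$\chi'''=\phi h(h+\eta)$ and $\chi''''=\phi h(h^2+3h\eta+\eta^2+\eta')$. The
chain rule gives
\begin{align*}
\frac{\Phi_{i\bar jk\bar l}A^{i\bar j}A^{k\bar l}}{\phi h}
={}&-\frac{\RR(A)}h+|A|^2+(\tr A)^2+\Sigma_S+(h+\eta)(E+2W)\\
&+(h^2+3h\eta+\eta^2+\eta')q^2,\\[3pt]
\Phi_{ik\bar b}={}&h(\tg_{i\bar b}p_k+\tg_{k\bar b}p_i)+\phi h\,t_{ik}\bar p_b.
\end{align*}
By the second identity,
$\tg^{a\bar b}\Phi_{ik\bar b}\Phi_{\bar j\bar la}A^{i\bar j}A^{k\bar l}$ equals
$\phi h$ times
\[
2hW+4h^2q^2+2h\big(E-2(h-\eta)q^2\big)+\phi h|p|^2_{\tg}\,\Sigma_t.
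\]
Subtract, and use $\Sigma_t=\Sigma_S-(h-\eta)E+(h-\eta)^2q^2$.
\end{proof}

\subsection{Two criteria for negativity}
We call a profile $\chi$, defined on $(-\infty,s_*)$ with $1<s_*\le\infty$,
\emph{admissible} if
\[
\chi(s)=e^s\ \text{ for } s\le0,\qquad 0\le\eta\le h/2,\qquad \eta'\ge0,\qquad
\eta\ge1/3\ \text{ for } s\ge1.
\]
Then $h\ge1$, so $\chi'(s)\ge e^s$. Also $(1/h)'=-\eta/h\ge-1/2$, so $h\le2$ for
$s\le1$.

In this subsection $\psi$ is strictly plurisubharmonic. Using normal coordinates
for $g$, we see that $R$ is the curvature of $g$ and $S=\nabla^{1,0}\partial\psi$.
Let $u=|p|_g^2$, and let $\|S\|$ be the operator norm. Where $u>0$, let $e$ be
the unit $(1,0)$-vector with $p(e)=\sqrt u$. Put $G=g+\eta\,p\otimes\bar p$.

\begin{lemma}\label{criteria}
Let $\chi$ be admissible, and consider a point where $u>0$.
\begin{enumerate}
\item[(a)] If $h\ge2\|R\|$ and $\eta u\ge2\max(1,\|S\|)^2$, then $\tg$ is
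negatively curved at the point.
\item[(b)] If $\|R\|\le\ep$, $\|S\|\le1+\ep$ and $\re S(e,e)\ge-\ep$, where
$0\le\ep\le1/2$, then
\[
-\tilde\RR(A)\ge\phi h\Big(\frac u{16(1+u)^2}-5\ep\Big)|A|_G^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $1-\phi h|p|^2_{\tg}=(1+hu)^{-1}$ and
\[
|A|^2+(\tr A)^2+2\eta W=|A|_G^2+(\tr_GA)^2-2\eta^2q^2,
\]
while $\eta'+h\eta-2\eta^2\ge0$. Let $t_1\ge t_2\ge\cdots$ be the singular values
of $t$ with respect to $G$. In a $G$-unitary frame diagonalizing the symmetric
tensor $t$,
\[
\Sigma_t=\sum_{i,j}t_it_j(A^{i\bar j})^2\ge-t_1t_2|A|_G^2,
\]
because the diagonal entries of $A$ are real. Put
\[
\mu=(h-\eta)|p|_G^2=\frac{(h-\eta)u}{1+\eta u},\qquad\text{so that}\qquad
1+hu=(1+\mu)(1+\eta u).
\]
Since $G\ge g$, formula \eqref{main} yields
\begin{equation}\label{lower}
-\frac{\tilde\RR(A)}{\phi h}\ge
\Big(1-\frac{\|R\|}h-\frac{t_1t_2}{(1+\mu)(1+\eta u)}\Big)|A|_G^2.
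\end{equation}
Now $t_1\le\|S\|+\mu$, and $t_2\le\|S\|$ because $t-S$ has rank at most one. This
proves (a).

For (b), take a $G$-unitary frame whose first vector $e_1$ is a positive multiple
of $e$. Then $t=S-\mu\,e_1^*\otimes e_1^*$. For a unit vector $\xi=(\xi_1,\xi')$,
\[
\re\big(S(\xi,e_1)\bar\xi_1\big)\ge-\ep-(1+\ep)|\xi_1||\xi'|\ge-\tfrac12(1+3\ep).
\]
Hence
\[
|t(\xi,\cdot)|^2\le(1+\ep)^2+(1+3\ep)\mu+\mu^2\le(1+2\ep)^2(1+\mu+\mu^2),
\]
and therefore
\[
\frac{t_1t_2}{1+\mu}\le1-\frac\mu{2(1+\mu)^2}+4\ep.
\]
If $\eta\ge1/3$, the bracket in \eqref{lower} is at least $u/(3+u)-5\ep$.
Otherwise $h\le2$, so $u/(2+2u)\le\mu\le2u$. On this interval $\mu/(1+\mu)^2$
has its minimum at an endpoint, and so is at least $u/(8(1+u)^2)$. Both cases
give (b).
\end{proof}

\begin{lemma}\label{profiles}
\begin{enumerate}
\item[(a)] There is an admissible $\chi$ with $s_*\le3$, such that $\chi''$ is a
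constant multiple of $(s_*-s)^{-3}$ for $s\ge1$.
\item[(b)] For any nondecreasing function $\Lambda\ge1$ there is an admissible
$\chi$ with $s_*=\infty$ and $\eta\ge\Lambda$ on $[4,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to give $h$. For (a), take $1/h$ smooth and concave, equal to $1$ for
$s\le0$ and of slope $-1/2$ for $s\ge1$. Let $s_*$ be its zero.

For (b), take a smooth nondecreasing $L$ that vanishes for $s\le0$ and satisfies
$L(s)\ge4\Lambda(s+3)$ for $s\ge1$. Solve
\[
h'=h\eta,\qquad \eta=\frac{hL}{h+2L},\qquad h(0)=1.
\]
The solution is global since $\eta\le L$. The function $\eta$ is nondecreasing,
$\eta\le h/2$, and $\eta\ge4/9$ for $s\ge1$. Suppose $\eta(s)<\Lambda(s)$ for
some $s\ge4$. From $1/\eta=1/L+2/h$ we get $h(s)\le4\Lambda(s)$. So on $[s-3,s]$
we have $h\le L$, and hence $(1/h)'\le-1/3$. This is impossible, as $0<1/h\le1$.
\end{proof}

\section{The Heisenberg ansatz}\label{heis}

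\subsection{The curvature}
Let $g_M=\ddb f$ be a K\"ahler metric on a manifold $M$ of complex dimension
$n=m-1\ge1$. On $M\times\C$ take $\psi=f+w+\bar w$. Given a positive function $F$
on $(0,\infty)$, determine $\chi$ by $\chi'=\phi$ and $d\phi/ds=F(\phi)$. With
$\zeta=\im\partial\psi$ we obtain
\begin{equation}\label{calabi}
\tg=\phi\,g_M+2F\zeta^2+\frac{d\phi^2}{2F}.
\end{equation}
Suppose that $g_M$ is complete and $\int F^{-1/2}d\phi$ diverges at both $0$ and
$\infty$. Then $\tg$ is complete. Indeed, along a curve of finite length $\phi$
stays in a compact interval. So the projection to $M$ has finite length, and then
the terms in $d\phi$ and $\zeta$ bound $\re w$ and $\im w$.

Lemma~\ref{formula} applies in normal coordinates on $M$, with
$\phi h|p|^2_{\tg}=1$. Use a $\tg$-unitary frame whose first vector is
proportional to $\partial_w$, and write
\[
A=\begin{pmatrix}a&c^*\\ c&B\end{pmatrix}.
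\]
Let a dot denote $d/d\phi$. Since $h=F/\phi$ and $\eta=\phi\dot h$, formula
\eqref{main} becomes
\begin{equation}\label{calabi-curv}
-\tilde\RR(A)=-\phi\,\RR(A)+\frac F{\phi^2}\big(|B|^2+(\tr B)^2\big)
+2\dot h\,\big(a\tr B+|c|^2\big)+\ddot F a^2.
\end{equation}
If $A$ is the matrix of a plane, $\RR(A)$ is the curvature of $g_M$ evaluated on
the projections of the two basis vectors.

\subsection{Sectional curvature of the solitons}\label{solitons}
For $M=\C^n$ and $f=|z|^2/2$, the metric \eqref{calabi} is invariant under the
Heisenberg group. The soliton of \cite[subsection 5.4.1]{mr} is the case
\[
F=(-1)^m\frac{m!}{\phi^{m-1}}
\Big(\sum_{k=0}^m\frac{(-\phi)^k}{k!}-e^{-\phi}\Big)
=\phi^2\int_0^1(1-s)^me^{-s\phi}\,ds,
\]
the second equality being Taylor's formula.

\begin{proof}[Proof of Theorem~\ref{conj}]
Two integrations by parts give
\[
\frac F\phi=1-m\int_0^1(1-s)^{m-1}e^{-s\phi}ds,\qquad
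F=\phi-m+m(m-1)\int_0^1(1-s)^{m-2}e^{-s\phi}ds.
\]
Let $B_\circ$ be the trace-free part of $B$. Substituting in \eqref{calabi-curv}
with $\RR=0$, we find that the terms in $a$ and $\tr B$ form a perfect square:
\begin{equation}\label{laplace}
-\tilde\RR(A)=\int_0^1Q_s(A)\,e^{-s\phi}\,ds,
\end{equation}
where
\begin{align*}
Q_s(A)={}&(1-s)^m|B_\circ|^2+2ms(1-s)^{m-1}|c|^2\\
&+\frac m{m-1}(1-s)^{m-2}\big((1-s)\tr B+(m-1)sa\big)^2.
\end{align*}
For $A\ne0$ this is a nonzero polynomial in $s$, nonnegative on $[0,1]$. So
\eqref{laplace} is positive, and decreases strictly to zero as $\phi\to\infty$.
Its limit at $\phi=0$ is $(|A|_{\tg}^2+(\tr_{\tg}A)^2)/(m+1)$. By \eqref{plane},
\[
-\frac{1+3\omega(e,e')^2}{2(m+1)}<\Sec(e,e')<0,
\]
and both bounds are approached.
\end{proof}

\subsection{Other bases}

\begin{prop}\label{bases}
Let $g_M=\ddb f$ be complete with $\Sec\le0$. Then $M\times\C$ has a complete
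negatively curved K\"ahler metric, and the domain $\{f+w+\bar w<0\}$ has a
complete K\"ahler metric with $\Sec\le-1$.
\end{prop}

\begin{proof}
On planes, the first term of \eqref{calabi-curv} is nonnegative. For the first
claim use the soliton profile $F$. It satisfies $F\le\min(\phi,\phi^2)$, so
$\psi$ ranges over all of $\R$ and $\tg$ is complete. For the second claim use
$F=2\phi^2$ and $\psi=-1/(2\phi)$. The last three terms of \eqref{calabi-curv}
then add up to $2(|A|_{\tg}^2+(\tr_{\tg}A)^2)$, which is at least $1$ by
\eqref{plane}.
\end{proof}

\section{K\"ahler metrics near a totally real submanifold}\label{real}

Throughout this section $X$, $N$ and $g_N$ are as in Theorem~\ref{tube}, with
$m=\dim_\C X$ and $d=\dim N$. A function is $O_N(j)$ if it is locally bounded by
a multiple of the $j$-th power of the distance to $N$.

\subsection{The flat model}
On $\C^d\times\C^{m-d}$, with coordinates $(z,w)$, let
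\[
\psi_0=2|\im z|^2+|w|^2,\qquad g_0=\ddb e^{\psi_0}.
\]
For $\psi_0$ we have $g_{i\bar j}=\delta_{ij}$, $R=0$, $S=-\sum dz_j^2$ and
$u=4|\im z|^2+|w|^2$. Where $u>0$ we have $S(e,e)=4|\im z|^2/u\ge0$. The proof of
Lemma~\ref{criteria}(b), with $h=1$ and $\eta=\ep=0$, shows that $g_0$ is
negatively curved off $\R^d$, with $-\Sec$ at least a positive multiple of $u$
near $\R^d$. Along $\R^d$ it has flat planes. The next lemma deals with these.
Its constants do not depend on how negative the curvature of the submanifold is.

\begin{lemma}\label{core}
There are $\ep_1,r_1>0$, depending only on $m$ and $d$, with the following
property. Let $\tg$ be a K\"ahler metric on the unit ball of $\C^m$, equal to
$g_0$ at the origin and within $\ep_1$ of $g_0$ in $C^4$. Suppose that a
negatively curved totally geodesic submanifold passes through the origin, with
tangent space $\R^d$. Then $\tg$ is negatively curved at $\exp_0\nu$ for all
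$\nu\perp\R^d$ with $|\nu|\le r_1$.
\end{lemma}

\begin{proof}
For such $\nu$ and a real plane $\Pi\subset\C^m$, let $\kappa(\nu,\Pi)$ be minus
the curvature of the parallel translate of $\Pi$ to $\exp_0\nu$. Let $\kappa_0$
be the same function for $g_0$. Then $\kappa\to\kappa_0$ in $C^2$ as $\ep_1\to0$.
Both functions are invariant under $\Pi\mapsto e^{i\theta}\Pi$. Consider the
compact submanifold
\[
\mathcal Z=\{(0,e^{i\theta}\Pi):\ \theta\in\R,\ \Pi\subset\R^d\}.
\]

We claim that, for small $r_1$, the function $\kappa_0\ge0$ vanishes exactly on
$\mathcal Z$, and that its Hessian is positive definite normal to $\mathcal Z$.
As noted above, $\kappa_0\ge\mathrm{const}\cdot|\nu|^2$. So it is enough to check
the claim on $\nu=0$, where \eqref{main} gives
\[
\kappa_0=2\sum_{i,j\le d}(\re A^{i\bar j})^2
+\sum_{\max(i,j)>d}|A^{i\bar j}|^2+(\tr A)^2.
\]
If this vanishes, $A$ is $i$ times a real skew matrix of rank two on $\R^d$. It
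is then a multiple of the matrix of a plane $\Pi\subset\R^d$, and our plane is
some $e^{i\theta}\Pi$. Next, vary a basis $e_1,e_2$ of a plane in $\R^d$ with
velocities $\xi',\zeta'$. The Hessian vanishes only if $\xi',\zeta'\in\C^d$ and
the symmetric products $\im\xi'\odot e_2$ and $\im\zeta'\odot e_1$ agree. This
forces $(\im\xi',\im\zeta')=\theta(e_1,e_2)$, so the variation is tangent to
$\mathcal Z$. The claim follows.

Now consider $\kappa$. It is positive on $\mathcal Z$ by the Gauss equation. We
check that its derivatives normal to $\mathcal Z$ vanish, and may do so at a
plane in $\R^d$ with orthonormal basis $a,b$. By the Codazzi equation, the
curvature tensor vanishes along the submanifold whenever exactly one argument is
normal. This disposes of normal variations of the plane. The same vanishing holds
for tangential covariant derivatives of the curvature, since the tangent and
normal bundles are parallel. By the second Bianchi identity,
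$(\nabla_\nu R)(a,b,b,a)=0$.

For small $\ep_1$, then, $\kappa$ starts out positive with zero derivative along
each normal geodesic of $\mathcal Z$, and is convex along it for a fixed length.
So $\kappa>0$ on a fixed neighborhood of $\mathcal Z$. Outside that neighborhood
$\kappa_0$ has a positive lower bound, so $\kappa>0$ there too.
\end{proof}

\subsection{Three auxiliary functions}

\begin{lemma}\label{rho}
There is a smooth function $\rho=O_N(2)$ near $N$ with the following properties.
At each $x\in N$ there are holomorphic coordinates centered at $x$, in which
$T_xN=\R^d$ and $\rho=\psi_0$ to second order. For the K\"ahler metric
$\ddb\rho$, the submanifold $N$ is totally geodesic with induced metric $g_N$.
\end{lemma}

\begin{proof}
Write $TX|_N=TN\oplus JTN\oplus E$, with $E$ a hermitian vector bundle. Using a
tubular neighborhood, take $\rho=2|y|^2+|w|^2$ for $(y,w)\in JTN\oplus E$, where
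$2|y|^2=g_N(Jy,Jy)$. This has all the properties, except that the second
fundamental form $\mathrm{II}$ may be nonzero.

Adding a function $\gamma=O_N(3)$ does not change the metric along $N$. It
changes $g_{k\bar l}\Gamma^k_{ij}$ there by $\gamma_{ij\bar l}$. Cubic terms in
$y$ therefore change $\langle\mathrm{II}(a,b),Jc\rangle$ by an arbitrary
symmetric cubic form on $TN$. Terms quadratic in $y$ and linear in $w$ change
the $E$-component of $\mathrm{II}$ arbitrarily. Since $d\rho=0$ on $N$, the
K\"ahler form pulls back to zero on $N$. Hence $\langle\mathrm{II}(a,b),Jc\rangle$
is totally symmetric, and $\mathrm{II}$ can be cancelled.
\end{proof}

As $g_N$ is complete, $N$ has a smooth proper function $r\ge0$ with $|dr|\le1$.
Extend it so that $dr$ vanishes on the normal bundle, and add $\lambda\rho$ for a
sufficiently large function $\lambda$. On a small closed neighborhood of $N$ we
then have
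\begin{equation}\label{r}
r \text{ is proper, bounded below and plurisubharmonic},\qquad |dr|_{\ddb\rho}\le2.
\end{equation}

The third function will govern the width of the tube. Fix any Riemannian metric
on $X$.

\begin{lemma}\label{beta}
Given a positive continuous function $\beta_*$ on $N$, there is a smooth
$\beta:X\to\C$ with $\bar\partial\beta=O_N(3)$ and $|\nabla^j\beta|\le1$ for
$j\le6$, such that $0<\beta<\beta_*$ on $N$.
\end{lemma}

\begin{proof}
We use almost holomorphic extensions, as in \cite{hw}. For a smooth map $f$ on
$\R^m$, put
$\hat f(x+iy)=\sum_{|\alpha|\le3}\partial^\alpha f(x)(iy)^\alpha/\alpha!$. Then
$\bar\partial\hat f=O(|y|^3)$. Locally $N$ lies in the image of a totally real
embedding $\gamma$ of an open subset of $\R^m$, and $\hat\gamma$ is a
diffeomorphism near that subset. For a bump function $f\ge0$, cut off $\hat f$ in
the $y$ direction and compose with $\hat\gamma^{-1}$. The result has small
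compact support and is nonnegative on $N$, and its $\bar\partial$ is $O_N(3)$.
Let $\beta$ be a locally finite sum of such functions with small positive
coefficients.
\end{proof}

\subsection{The potential}
Fix any tubular neighborhood of $N$, modelled on a Euclidean vector bundle. Write
its points as $(x,v)$, and let $V$ be the Euler vector field of the fibers. Define
\begin{equation}\label{Psi}
D=\re\beta^{20},\qquad \Psi=\frac\rho D+\log D,\qquad
T=\{(x,v):|v|^2\le4\beta(x)^{19}\}.
\end{equation}

\begin{prop}\label{local}
If $\beta_*$ is small enough, then $T$ is closed in $X$, $\Psi$ is smooth and
strictly plurisubharmonic near $T$, and the following hold on $T$.
\begin{enumerate}
\item[(a)] $\Psi<0$ on $N$, and $V\Psi>0$ wherever $\Psi\ge0$. If
$|v|^2\ge\beta(x)^{19}$, then $\Psi\ge\beta(x)^{-1/2}\ge5$.
\item[(b)] For every admissible $\chi$, the metric $\tg=\ddb\chi(\Psi)$ is
negatively curved on $\{\Psi<s_*\}$, and $N$ is totally geodesic with induced
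metric $g_N$.
\item[(c)] \eqref{r} holds on $T$, and $|dr|_{\tg}\le4$.
\end{enumerate}
\end{prop}

\begin{proof}
The charts of Lemma~\ref{rho} can be chosen with locally uniform bounds. Below,
$C$ denotes positive quantities that are locally bounded in $x\in N$ and
independent of $\beta$. We take $\beta_*$ so small that $C\beta(x)^{1/4}$ is as
small as we need at every $x$. Constants implied by $O(\cdot)$ depend only on $m$.

Fix $x\in N$, and put $b=\beta(x)$ and $\delta=b^{10}$, so that $D(x)=\delta^2$.
In the chart at $x$ define
\[
\psi_x(Z)=\Psi(\delta Z)-\log\delta^2,\qquad |Z|\le1/b.
\]
On this ball, Taylor's formula gives
\begin{equation}\label{taylor}
\|\beta(\delta Z)/b-1\|_{C^6}\le Cb^8,\qquad
\|\delta^{-2}\rho(\delta Z)-\psi_0\|_{C^6}\le Cb^7.
\end{equation}
Hence $\|\delta^{-2}D(\delta Z)-1\|_{C^6}\le Cb^8$. Since
$\|\psi_0\|_{C^6}=O(b^{-2})$, we get
\begin{equation}\label{close}
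\|\psi_x-\psi_0\|_{C^6}\le Cb^6\le b^5.
\end{equation}
The fiber of $T$ over $x$ lies in $|Z|\le Cb^{-1/2}\le1/(2b)$. In particular
$\Psi$ is strictly plurisubharmonic there.

For (a), note that $\Psi=\log D<0$ on $N$. On $T$ we have $V\rho\ge\rho$ and
$|VD|\le Cb^8D\le D/2$. Where $\Psi\ge0$ we have $\rho/D\ge1$, so
\[
V\Psi=\frac{V\rho}D-\Big(\frac\rho D-1\Big)\frac{VD}D\ge\frac\rho{2D}>0.
\]
If $|v|^2\ge b^{19}$, then $\Psi\ge(Cb)^{-1}+20\log b-1\ge b^{-1/2}$.

For (c), estimates \eqref{taylor} and \eqref{close} give
\[
\tg\ge e^\Psi\,\ddb\Psi\ge\tfrac14\,\ddb\rho,
\]
and we apply \eqref{r}.

We turn to (b). Near $N$ we have $\chi(\Psi)=e^\Psi=D+\rho+O_N(4)$, and
$\ddb D=O_N(2)$ by Lemma~\ref{beta}. So $\tg$ and $\ddb\rho$ agree to first order
along $N$. This proves the assertions about $N$.

Consider a point $Z$ in the fiber over $x$, and let $u$, $S$, $R$ refer to
$\Psi$. Let $u_0>0$ be a small constant, depending only on $m$ and $d$, to be
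fixed below.

Suppose first that $u\ge u_0$. By \eqref{close}, the metric $\ddb\psi_x$ is
within $O(b^5)$ of the standard one in $C^2$. Also $p$ is within $O(b^5)$ of its
model value, and $|p|=O(1/b)$. Therefore $S$ is within $O(b^4)$ of its model
value. The hypotheses of Lemma~\ref{criteria}(b) thus hold with $\ep=O(b^4)$, if
$b$ is small in terms of $u_0$. On the other hand $u_0\le u=O(b^{-2})$, so
$u/(1+u)^2$ is at least a fixed multiple of $\min(u_0,b^2)$. For small $b$ the
curvature is negative.

Suppose now that $u<u_0$. Then $Z$ lies within $2\sqrt{u_0}$ of $\R^d$. In the
rescaled chart $N$ is a graph over $\R^d$ of height at most $Cb^8$. Near $Z$ we
have $\Psi<0$, so $\delta^{-2}\tg=\ddb e^{\psi_x}$ there. This is close to $g_0$,
which is invariant under translations along $\R^d$. Hence our point has a
$\tg$-nearest point $x'\in N$, at distance $O(\delta\sqrt{u_0})$. By
\eqref{taylor}, the scale $\delta'=\beta(x')^{10}$ satisfies $\delta'\ge\delta/2$.
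Fix $u_0$ so that this distance is at most $r_1\delta'$. By \eqref{close} at
$x'$, Lemma~\ref{core} applies to $(\delta')^{-2}\tg$ in the rescaled chart at
$x'$. Again the curvature is negative.
\end{proof}

\subsection{A complete metric on the tube}

\begin{proof}[Proof of Theorem~\ref{tube}]
Choose $\beta_*$ so that $T$ lies in the given neighborhood. Take $\chi$ from
Lemma~\ref{profiles}(a), and let $\Omega=T\cap\{\Psi<s_*\}$. By
Proposition~\ref{local}(a), each ray in a fiber of $T$ crosses the level $s_*$
exactly once, and transversally. So $\Omega$ is an open tubular neighborhood of
$N$. The curvature and the statements about $N$ are given by
Proposition~\ref{local}(b).

We have $|d\Psi|^2_{\tg}\le2/\chi''(\Psi)$, and $\sqrt{\chi''}$ is not integrable
at $s_*$. So $\Psi$ stays away from $s_*$ along a curve of finite length. By
Proposition~\ref{local}(c), $r$ is bounded along such a curve. The curve
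therefore stays in a compact subset of $\Omega$, and $\tg$ is complete.

Finally, $\chi(\Psi)+r$ is a strictly plurisubharmonic exhaustion of $\Omega$.
Hence $\Omega$ is Stein by Grauert's theorem \cite{gr}.
\end{proof}

\section{Complete metrics on Stein manifolds}\label{global}

We first treat a Stein manifold which itself carries a negatively curved
Riemannian metric. That metric need bear no relation to the complex structure.
Recall that a Stein manifold of dimension $n$ has a proper holomorphic embedding
in $\C^k$ for every $k\ge2n+1$ (see \cite{fo}).

\begin{prop}\label{stein}
Let $H:M\to\C^k$ be a proper holomorphic embedding, and let $g_N$ be a complete
negatively curved Riemannian metric on $M$. Then $X=M\times\C^k$ has a complete
negatively curved K\"ahler metric, for which the graph $N=\{w=\overline{H(z)}\}$
is totally geodesic and isometric to $(M,g_N)$.
\end{prop}

The proof occupies the next two subsections.

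\subsection{Extending the potential}
The graph $N$ is totally real, as $H$ is an immersion. The fiber coordinate
$v=w-\overline{H(z)}$ makes all of $X$ a tubular neighborhood of $N$. The function
\[
\sigma=|v|^2=|w|^2+|H|^2-2\re\textstyle\sum_jw_jH_j
\]
satisfies $\ddb\sigma=\ddb|w|^2+\omega_H$, where $\omega_H=\ddb|H|^2$. In
particular it is strictly plurisubharmonic. Note that $V\sigma=2\sigma$, and that
$V$ annihilates functions of $z$.

Apply Proposition~\ref{local}, and put $\ell(z)=\beta(z,\overline{H(z)})^{19}$.
Then $T=\{\sigma\le4\ell\}$. By decreasing $\beta_*$ we may assume that
$\ell\to0$ at infinity and that $\pm\ddb\ell\le\omega_H/4$.

\begin{lemma}\label{extend}
There is a smooth strictly plurisubharmonic function $\hat\Psi$ on $X$ which
equals $\Psi$ on $\{\sigma\le\ell\}$. On $Y=\{\sigma\ge\ell\}$ it is proper, is
at least $5$, and has no critical points.
\end{lemma}

\begin{proof}
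Fix a smooth $\varkappa:\R\to[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on
$[3,\infty)$. Let $\Psi_1=\varkappa(\sigma/\ell)\Psi$, extended by zero. Put
$f_0=0$, and for $j\ge1$ put
\[
f_j(z)=-j\,\varkappa\big(|H|^2/(cj)^2\big).
\]
Here $c$ is a constant so large that $\pm\ddb f_j\le\omega_H/4$ for all $j$. The
functions
\[
\sigma_j=\sigma-\ell+f_j
\]
are strictly plurisubharmonic, and nonpositive on $\{\sigma\le\ell\}$. On any
compact set they are negative for all large $j$. The compact sets
\[
K_j=\{3c^2j^2\le|H|^2\le3c^2(j+1)^2\},\qquad j\ge0,
\]
cover $M$, and $\sigma_j=\sigma-\ell$ over $K_j$.

Let $\theta$ be smooth and convex, zero on $(-\infty,0]$, with $\theta'>0$ on
$(0,\infty)$. Define
\[
\hat\Psi=\Psi_1+\sum_{j\ge0}C_j\,\theta(\sigma_j),\qquad C_j>0.
\]
The sum is locally finite and vanishes on $\{\sigma\le\ell\}$. Each of its terms
is nonnegative and plurisubharmonic, and has nonnegative $V$-derivative. At
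points over $K_j$ with $\sigma>\ell$, the $j$-th term is strictly
plurisubharmonic and has positive $V$-derivative.

Choose $C_j$ so large that $C_j\theta(\ell)\ge j+5$ on $K_j$. Require also that
$\Psi_1+C_j\theta(\sigma_j)$ be strictly plurisubharmonic, with positive
$V$-derivative, on the compact set $\{z\in K_j,\ 2\ell\le\sigma\le3\ell\}$. We
have $\Psi_1=\Psi$ for $\sigma\le2\ell$ and $\Psi_1=0$ for $\sigma\ge3\ell$.
Proposition~\ref{local} thus shows that $\hat\Psi$ is strictly plurisubharmonic
on $X$, and that $V\hat\Psi>0$ on $Y$.

On the part of $Y$ over $K_j$ we have $\hat\Psi\ge\min(\beta^{-1/2},j+5)\ge5$,
and $\hat\Psi\to\infty$ as $\sigma\to\infty$. Since $\beta\to0$ at infinity on
$N$, the function $\hat\Psi$ is proper on $Y$.
\end{proof}

\subsection{Curvature and completeness}
Let $u$, $S$, $R$ now refer to $\hat\Psi$. By Lemma~\ref{extend} there is a
nondecreasing function $\Lambda\ge1$ such that
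\[
\Lambda(\hat\Psi)\ge\|R\|\quad\text{and}\quad
\Lambda(\hat\Psi)\,u\ge2\max(1,\|S\|)^2\qquad\text{on } Y.
\]
Take $\chi$ from Lemma~\ref{profiles}(b), and let $\tg=\ddb\chi(\hat\Psi)$. As
$h\ge2\eta\ge2\Lambda$ on $Y$, Lemma~\ref{criteria}(a) shows that $\tg$ is
negatively curved on $Y$. Off $Y$ this follows from Proposition~\ref{local}(b),
which also gives the statements about $N$.

Suppose that a curve of finite length eventually leaves every compact set. Since
$\chi''\ge1$ on $[0,\infty)$, the function $\hat\Psi$ is bounded above along it.
As $\hat\Psi$ is proper on $Y$, the curve eventually stays in
$\{\sigma<\ell\}\subset T$. There $r$ is bounded along it, by
Proposition~\ref{local}(c). This is a contradiction, because $r$ is proper on
$T$. So $\tg$ is complete, and Proposition~\ref{stein} is proved. \qed

\subsection{Passing to the homotopy type}\label{final}
We recall from \cite{bo} that if $(P,g_P)$ is complete with $\Sec\le0$, then
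$ds^2+e^{2s}g_P$ is a complete metric on $\R\times P$ with $\Sec\le-1$.

\begin{proof}[Proof of Theorem~\ref{oka}]
Clearly (ii) implies (i). Assume (i). By warping, we obtain a complete negatively
curved manifold $N$ of dimension at least two, together with a smooth homotopy
equivalence $\alpha:N\to M$. Let $\iota:N\to\R^j\subset\C^j$ be a proper
embedding. Then $(\alpha,\iota)$ is a proper totally real embedding of $N$ in
$X=M\times\C^j$, and it is a homotopy equivalence.

By Theorem~\ref{tube}, a tubular neighborhood $\Omega$ of $N$ in $X$ has a
complete negatively curved metric. By warping, so does $\Omega\times\R^{2l}$. For
large $l$, Lemma~\ref{mazur} below shows that $\Omega\times\R^{2l}$ is
diffeomorphic to $X\times\R^{2l}$. So the Stein manifold $M\times\C^{j+l}$ has a
complete negatively curved Riemannian metric. Proposition~\ref{stein}, applied to
this manifold, gives (ii).
\end{proof}

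\begin{proof}[Proof of Corollary~\ref{types}]
By warping, we may assume that the given manifold $N$ is negatively curved and of
dimension at least two. Embed it properly in $\R^j\subset\C^j$.
Theorem~\ref{tube} gives a Stein domain $\Omega\subset\C^j$, homotopy equivalent
to $N$, with a complete negatively curved metric $\ddb f$. The domain
$\{f+w+\bar w<0\}\subset\Omega\times\C$ is pseudoconvex and has the same homotopy
type. Now apply Proposition~\ref{bases}.
\end{proof}

\appendix
\section{Stable diffeomorphism}

The following is a case of Mazur's theorem \cite{ma}; see \cite{si} for open
manifolds. We include a proof by engulfing, to make clear that no compactness or
properness is required of the homotopy equivalence.

\begin{lemma}\label{mazur}
Let $N$ be a properly embedded submanifold of a manifold $X$, whose inclusion is
a homotopy equivalence. Let $\Omega$ be an open tubular neighborhood of $N$. If
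$l\ge2\dim_\R X+2$, then $U=\Omega\times\R^l$ is diffeomorphic to
$Y=X\times\R^l$.
\end{lemma}

\begin{proof}
Identify $N$ with $N\times0$. We first show that any compact $K\subset Y$ is
carried into $U$ by a diffeomorphism of $Y$ equal to the identity near $N$.

A closed tubular neighborhood of $N$ is a strong deformation retract of $X$. So
there is a smooth homotopy $r_s:X\to X$ with $r_0=\mathrm{id}$ and
$r_1(X)\subset\Omega$, fixed on an open set $W\supset N$. Take a smooth
$\lambda\ge0$ that vanishes near $N$, with $\{\lambda=0\}\subset W$. Let
$\iota:X\to\R^{l-1}$ be an embedding, and put $j=(\lambda,\lambda\iota)$.
Consider the maps
\[
x\mapsto(x,sj(x)),\quad\text{followed by}\quad x\mapsto(r_s(x),j(x)),
\qquad 0\le s\le1.
\]
They are injective immersions, since $j$ embeds $\{\lambda>0\}$ and $r_s$ is the
identity on $W$. They are stationary near $N$, they send no point of
$X\setminus N$ to $N$, and the last of them has image in $U$. Let $K_0$ be the
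projection of $K$ to $X$. By isotopy extension, a diffeomorphism of $Y$ equal to
the identity near $N$ carries $K_0\times0$ into $U$. It remains to precompose
with a radial contraction of $\R^l$ that is the identity near $0$.

Next, this diffeomorphism $f$ can be chosen to fix a given compact set
$C\subset U$ pointwise. Indeed, $U$ is a vector bundle over $N$. So there is a
compact $C'\subset U$ such that $C$ can be pushed into any neighborhood of $N$ by
a diffeomorphism $\gamma$ supported in $C'$. Enlarge $K$ to contain $C'$, choose
$f$, and then choose $\gamma$ so that $f$ fixes $\gamma(C)$. Now replace $f$ by
$\gamma^{-1}f\gamma$.

Finally, exhaust $Y$ by compact sets $K_i$ and $U$ by compact sets $C_i$. Choose
a diffeomorphism $F_1$ of $Y$ with $F_1(K_1)\subset U$. Inductively let
$F_{i+1}=f_iF_i$, where $f_i$ fixes $F_i(K_i)\cup C_i$ pointwise and carries
$F_i(K_{i+1})$ into $U$. The maps $F_i$ stabilize on compact sets, and their
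limit is an open embedding of $Y$ in $U$. Its image contains every $C_i$.
\end{proof}

\end{document}
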